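\documentclass{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=2.2cm,bottom=2.2cm,left=3.2cm,right=3.2cm,includeheadfoot]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\Ham}{\mathrm{Ham}(M)}
\newcommand{\SDiff}{\mathrm{SDiff}_0(M)}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1}: \textsc{#2}}

\title{Contractibility of Hofer balls and contraction\\ of the hydrodynamic distance on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
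We study the mean curvature flow of area-preserving diffeomorphisms of a closed surface in relation to Hofer's metric and to the $L^2$ metric of ideal fluids. We prove that in positive genus all Hofer balls are contractible, which settles the strong form of the Lalonde--Savelyev conjecture for these surfaces. On the sphere, a ball of small radius $r$ contracts inside the ball of radius $r+Cr^2$. The main estimate shows that, at every positive time, the flow is continuous from the Hofer topology to the $C^\infty$ topology, so that the two topologies have the same homotopy type. Furthermore, for constant nonpositive curvature the flow contracts the $L^2$ distance. In particular, the Euler equations on a closed hyperbolic surface have no closed geodesics.
\end{abstract}

\section{Introduction}
{\let\thefootnote\relax\footnotetext{\emph{2020 Mathematics Subject Classification.} Primary: 53D05, 53E10. Secondary: 58D05, 35Q31.

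\emph{Key words and phrases.} Hofer's metric, Lagrangian mean curvature flow, delayed regularity, 2D Euler equations, closed geodesics.}}
Let $(M,g)$ be a closed, connected, oriented surface of constant curvature $\kappa\in\{-1,0,1\}$, and let $\SDiff$ be the identity component of its group of smooth area-preserving diffeomorphisms. This paper deals with the parabolic system
\begin{equation}\label{eq:mcf}
\begin{cases}
\partial_\tau f=\tr_{g+f^*g}\nabla df, &\text{on}\quad (0,\infty)\times M,\\
f(0,\cdot)=f_0\in\SDiff, &\text{on}\quad M,
\end{cases}
\end{equation}
which says that the graph of $f$ moves by mean curvature in $M\times M$. Wang \cite{wang1,wang2} proved that the solution is global and stays in $\SDiff$; see also Smoczyk \cite{smo2}. We denote it by $\Phi_\tau f_0$. Our aim is to use the semigroup $\Phi_\tau$ to study two classical distances between area-preserving maps.

Let $j$ be the rotation by $\pi/2$ in $TM$. A smooth path $(f_s)_{s\in[0,1]}$ in $\SDiff$ satisfies
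\begin{equation}\label{eq:path}
\partial_sf_s=u_s\circ f_s,\qquad u_s=j\beta_s^\sharp,\qquad d\beta_s=0.
\end{equation}
It is called Hamiltonian if $\beta_s=dK_s$, and $\Ham$ is the group of maps joined to the identity by Hamiltonian paths. The Hofer distance on $\Ham$ and the hydrodynamic distance on $\SDiff$ are
\begin{equation*}
d_H(f,h)=\inf\int_0^1\osc K_s\,ds,\qquad d_2(f,h)=\inf\int_0^1\|u_s\|_{L^2}\,ds,
\end{equation*}
where $\osc=\max-\min$. The first infimum is taken over Hamiltonian paths from $f$ to $h$, and the second one over all paths. The function $d_H$ is a bi-invariant metric \cite{hofer,lm,pol}. The metric $d_2$ is right-invariant, and the geodesics of the underlying Riemannian structure are the flows of the incompressible Euler equations \cite{arnold,em}.

Let $B_r=\{f\in\Ham: d_H(\id,f)<r\}$. Lalonde and Savelyev \cite{ls} conjectured that, on every closed symplectic manifold, the Hofer ball of a sufficiently small radius is contractible. In the \emph{strong form} of the conjecture the contraction takes place in the ball, while in the \emph{weak form} it takes place in the whole group. The difficulty is that a small Hofer ball is not contained in any chart. For instance, on $\R^2/\mathbb Z^2$ the shears
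\begin{equation}\label{eq:shear}
h_n(x_1,x_2)=\big(x_1+\tfrac14\sin(2\pi nx_2),\,x_2\big)
\end{equation}
converge to the identity for $d_H$, but not even in measure.

Evidence for the weak form was given in \cite{ls}. The closest earlier work is that of Savelyev \cite{sav}, who proved variants of the conjecture for spaces of short loops in the Hamiltonian groups of surfaces, by means of holomorphic curves. We also recall that, with the $C^\infty$ topology, $\Ham$ has the homotopy type of $SO(3)$ if $M$ is the sphere and is contractible otherwise, as a consequence of \cite{smale,ee}. Thus in positive genus only the strong form is in question. We are not aware of any closed manifold for which the strong form was known.

Our first result describes the topology of Hofer balls in dimension two. By Moser's theorem, every area form is a multiple of the area form of a metric of constant curvature, so the statement covers all closed symplectic surfaces.

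\begin{thm}\label{thm:balls}
The following statements hold. In (i) and (ii), the balls may be given either the $C^\infty$ topology or the Hofer topology.
\begin{enumerate}
\item[(i)] If $M$ has positive genus, then $B_r$ is contractible in itself for every $r>0$.
\item[(ii)] If $M$ is the sphere, there exist $r_0,C>0$ such that the inclusion $B_r\to B_{r+Cr^2}$ is null-homotopic for every $r\le r_0$.
\item[(iii)] In every genus, the identity map $(\Ham,C^\infty)\to(\Ham,d_H)$ is a homotopy equivalence.
\end{enumerate}
\end{thm}

Hence the weak form of the conjecture holds on all closed surfaces, and the strong form holds in positive genus with no restriction on the radius. On the sphere we miss the strong form by the term $Cr^2$, which we are not able to remove. The homotopies are built from \eqref{eq:mcf}, thanks to the following estimates.

\begin{thm}\label{thm:flow}
The semigroup $\Phi_\tau$ preserves $\Ham$, and
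\begin{equation}\label{eq:hofercontr}
d_H(\Phi_\tau f,\Phi_\tau h)\le e^{\kappa\tau}d_H(f,h),\qquad\forall f,h\in\Ham,\quad\forall\tau\ge0.
\end{equation}
Moreover, for every $h\in\Ham$ there exist $\tau_0,c,C>0$ such that every $f\in\Ham$ satisfies
\begin{equation}\label{eq:delayed}
\|\Phi_\tau f-\Phi_\tau h\|_{C^1}\le C\,\frac{d_H(f,h)}{\tau},\qquad\text{whenever}\quad d_H(f,h)<c\tau\quad\text{and}\quad\tau\le\tau_0.
\end{equation}
Finally, for every $\tau>0$ the map $\Phi_\tau:(\Ham,d_H)\to(\Ham,C^\infty)$ is continuous.
\end{thm}

No norm of $f$ other than its Hofer distance from $h$ enters \eqref{eq:delayed}. For shears such as \eqref{eq:shear}, the system \eqref{eq:mcf} reduces to the curve shortening flow. For that flow, Sobnack and Topping \cite{st} discovered that regularity sets in after a waiting time proportional to an enclosed area, and \eqref{eq:delayed} is a counterpart of their principle for Lagrangian surfaces. The invariance of $\Ham$ was observed in \cite{ht}.

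Our approach is to apply the flow to a whole Hamiltonian path. Its Hamiltonian then solves a heat equation on the moving graphs, by a computation of the type made by Oh \cite{oh} and Smoczyk \cite{smo1}. The new point is that the variation of the Gaussian density \emph{along the path} is controlled by the dissipation in Huisken's monotonicity formula \cite{huisken} together with the dissipation of this heat equation. Density bounds therefore pass from one end of the path to the other, with a delay proportional to its Hofer length, and White's regularity theorem \cite{white} applies.

The second part of the paper concerns the hydrodynamic distance, for which the choice of the metric $g$ matters.

\begin{thm}\label{thm:arnold}
It holds
\begin{equation}\label{eq:l2contr}
d_2(\Phi_\tau f,\Phi_\tau h)\le e^{\kappa\tau/2}d_2(f,h),\qquad\forall f,h\in\SDiff,\quad\forall\tau\ge0.
\end{equation}
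Moreover, $d_2$ is lower semicontinuous for the Hofer topology: if $h_n,h\in\Ham$ and $d_H(h_n,h)\to0$, then
\begin{equation}\label{eq:lsc}
d_2(\id,h)\le\liminf_{n\to\infty}d_2(\id,h_n).
\end{equation}
\end{thm}

The shears \eqref{eq:shear} show that the inequality \eqref{eq:lsc} can be strict. A semicontinuity property of the same kind was proved for the topological entropy by Alves and Meiwes \cite{am}, with Floer theory. When the path is itself a trajectory of \eqref{eq:mcf}, the identity behind \eqref{eq:l2contr}, applied to $f$ and $f^{-1}$, gives the weighted $L^2$ estimate for the mean curvature used in \cite{wang2}.

When instead the path is a fluid motion, the same identity provides a Lyapunov function for the Euler equations
\begin{equation}\label{eq:euler}
\partial_tu+\nabla_uu=-\nabla P,\qquad\diver u=0.
\end{equation}

\begin{corollary}\label{cor:closed}
Let $\kappa\le0$, $q>2$ and $T>0$. Let $u\in C([0,T];H^q)$ solve \eqref{eq:euler} on $M$, and let $X_t$ be its flow. Assume that $X_T$ is an isometry. Then $u=0$ if $\kappa=-1$, and $u$ is a constant vector field if $\kappa=0$. In particular, the group of $H^q$ area-preserving diffeomorphisms of a closed hyperbolic surface contains no nonconstant closed geodesic.
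\end{corollary}

Khesin, Misio\l ek and Shnirelman \cite[Section 5.3]{kms} ask whether such closed geodesics exist on surfaces of genus at least two, and suggest looking for a Lyapunov function. \textsc{Corollary \ref{cor:closed}} answers their question for closed hyperbolic surfaces. We do not treat variable curvature or surfaces with boundary, which are also part of the question. A different Lyapunov function, of microlocal nature, was constructed in \cite{shn}. In the flat case, a related uniqueness question for line-tied magnetic equilibria is studied in \cite{nb}.

\subsubsection*{Organization of the paper}
\textsc{Section \ref{sec:prelim}} fixes the notations and states the known results that we need. In \textsc{Section \ref{sec:hofer}} we prove \textsc{Theorem \ref{thm:flow}}, which is the union of \textsc{Proposition \ref{prop:contr}} and \textsc{Proposition \ref{prop:delayed}}, and we deduce \textsc{Theorem \ref{thm:balls}}. \textsc{Section \ref{sec:l2}} contains the proofs of \textsc{Theorem \ref{thm:arnold}} and \textsc{Corollary \ref{cor:closed}}.

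\section{Notations and preliminary results}\label{sec:prelim}

\subsection{Notations}
We fix an isometric embedding $M\subset\R^L$ and use it to define the $C^m$ norms of maps. We set $N=M\times M\subset\R^{2L}$, with projections $\pi_1,\pi_2$ and with
\[
J=(-j,j),\qquad\Omega=\langle J\,\cdot,\cdot\rangle .
\]
Then $N$ is a K\"ahler--Einstein manifold with Ricci form $\kappa\Omega$. The graph of a map in $\SDiff$ is Lagrangian, that is, $J$ exchanges its tangent and normal planes in $N$.

For a surface $\Sigma\subset N$, we write $B$ and $H=\tr B$ for its second fundamental form and its mean curvature vector in $N$. In \textsc{Section \ref{sec:hofer}}, the symbols $\nabla$, $\diver$, $\Delta$ and $\sharp$ applied to objects on $\Sigma$ refer to the induced metric. We denote by $\nabla^N$ the connection of $N$ and by $D$ the Euclidean gradient. The letter $s$ is the parameter along a path, $\tau$ is the time of \eqref{eq:mcf}, and $t$ is the time of \eqref{eq:euler}. Constants denoted by $C$ may change from line to line.

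\subsection{Hamiltonian diffeomorphisms near the identity}
We recall the description of maps close to the identity by generating functions; see \cite[Chapters 9 and 10]{ms}, and \cite{bp} for its use in Hofer geometry.

\begin{lemma}[Weinstein chart]\label{lem:chart}
There exist a $C^1$-neighbourhood $\mathcal U$ of $\id$ in $\Ham$ and a bijection $f\mapsto S_f$ from $\mathcal U$ onto a convex set of smooth functions with zero mean, with $S_{\id}=0$. This bijection and its inverse are continuous in $C^\infty$ and preserve smooth paths. Every smooth path $(f_s)$ in $\mathcal U$ is Hamiltonian, and its Hamiltonian satisfies
\begin{equation}\label{eq:hj}
\osc K_s=\osc\partial_sS_{f_s}.
\end{equation}
\end{lemma}

Here a neighbourhood of the diagonal in $N$ is identified with a neighbourhood of the zero section in $T^*M$. The graph of $f$ becomes the graph of a closed form, which is exact because the flux group of a surface is discrete, and $S_f$ is its primitive. Identity \eqref{eq:hj} is the Hamilton--Jacobi equation. Joining $\id$ to $f$ through the functions $sS_f$ and using right invariance, we see that $d_H$ and $d_2$ are continuous on $\Ham$ for the $C^\infty$ topology.

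\subsection{The mean curvature flow}
The following statement is contained in \cite[Theorems A and C]{wang1} and \cite{wang2}.

\begin{thm}[Wang]\label{thm:wang}
For every $f\in\SDiff$, the mean curvature flow in $N$ of the graph of $f$ exists smoothly for all $\tau\ge0$, and it consists of graphs of maps $\Phi_\tau f\in\SDiff$. If $\kappa=0$, then $\Phi_\tau f$ converges in $C^\infty$ to a translation as $\tau\to\infty$.
\end{thm}

Since \eqref{eq:mcf} is a strictly parabolic quasilinear system, $(\tau,f)\mapsto\Phi_\tau f$ is continuous in $C^\infty$ on $[0,\infty)\times\SDiff$, and smooth families of data give smooth families of solutions. Isometries are stationary solutions.

For a closed surface $\Sigma\subset N$, a point $y\in\R^{2L}$ and $\nu>0$, the Gaussian density ratio is
\[
\Theta(\Sigma;y,\nu)=\int_\Sigma\frac{1}{4\pi\nu}\exp\Big(-\frac{|z-y|^2}{4\nu}\Big)\,d\mathcal H^2(z).
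\]
If $\Sigma$ is smooth and embedded, then
\begin{equation}\label{eq:smalldensity}
\sup_y\Theta(\Sigma;y,\nu)\to1\qquad\text{as}\quad\nu\to0,
\end{equation}
uniformly on compact smooth families of such surfaces. We use White's theorem in its version for flows in a Riemannian manifold \cite[Section 4]{white}.

\begin{thm}[White]\label{thm:white}
There exist $\varepsilon_*,\ell_*,C>0$, depending only on $N\subset\R^{2L}$, with the following property. Let $0<\ell\le\ell_*$, and let $(\Sigma_\tau)$, $\tau\in[T-2\ell,T+\ell]$, be a smooth mean curvature flow of closed embedded surfaces in $N$. Assume that
\[
\Theta(\Sigma_{\tau-\nu};y,\nu)\le1+\varepsilon_*\qquad\text{for all}\quad y\in\R^{2L},\quad|\tau-T|\le\ell,\quad0<\nu\le\ell.
\]
Then $|B|\le C\ell^{-1/2}$ on $\Sigma_T$.
\end{thm}

We also need the usual estimates on the derivatives of the curvature; see for instance \cite[Section 3]{cy}. For a mean curvature flow of closed surfaces in $N$ and $T\le1$,
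\begin{equation}\label{eq:higher}
|B|\le CT^{-\frac12}\ \text{ on }[T/2,T]\quad\Longrightarrow\quad|\nabla^mB|\le C_mT^{-\frac{m+1}2}\ \text{ on }[3T/4,T],
\end{equation}
where $C_m$ depends only on $m$, $C$ and $N$.

\section{The flow and the Hofer distance}\label{sec:hofer}
We first compute how the velocity of a path evolves under the flow. We then compare the Gaussian densities at different points of the path, and we turn this comparison into \eqref{eq:delayed}. The topological consequences come last.

\subsection{Preliminaries}
Let $(f_s)_{s\in[0,1]}$ be a smooth path in $\SDiff$. We denote by $\Sigma_{s,\tau}$ the graph of $\Phi_\tau f_s$, and by $\beta=\beta_{s,\tau}$ the closed form associated by \eqref{eq:path} with the path $s\mapsto\Phi_\tau f_s$. Let $F=F_{s,\tau}:M\to\Sigma_{s,\tau}$ be the parametrization determined by
\[
\partial_\tau F=H,\qquad F_{s,0}(x)=(x,f_s(x)).
\]
We use $F$ to identify $M$ with $\Sigma_{s,\tau}$. The map $p=\pi_2\circ F$ is a diffeomorphism, and we set $\sigma=p^*\beta$.

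\begin{lemma}\label{lem:variation}
The normal part of $\partial_sF$ is $J\sigma^\sharp$, and
\begin{equation}\label{eq:sigma}
\partial_\tau\sigma=d(\diver\sigma)+\kappa\sigma.
\end{equation}
\end{lemma}

\begin{proof}
The normal part of a variation does not depend on the parametrization. Hence, for a tangent vector $e$,
\[
\langle\partial_sF,Je\rangle=\langle(0,u),Je\rangle=\beta(d\pi_2e)=\sigma(e),
\]
where $u$ is the velocity in \eqref{eq:path}. This is the first claim. We may thus write $\partial_sF=J\sigma^\sharp+\xi$ with $\xi$ tangent, and $H=J\alpha^\sharp$ for a one-form $\alpha$. In this notation,
\begin{equation}\label{eq:omega}
\Omega(\partial_sF,e)=-\sigma(e),\qquad\Omega(H,e)=-\alpha(e),\qquad\Omega(\partial_sF,H)=\alpha(\xi).
\end{equation}
Evaluating the identity $d(F^*\Omega)=0$ on $(\partial_s,\partial_\tau,e)$, we obtain
\begin{equation}\label{eq:closed}
\partial_\tau\sigma=\partial_s\alpha-d\big(\alpha(\xi)\big).
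\end{equation}

To compute $\partial_s\alpha$, fix $\tau$ and let $e_1,e_2$ be a local oriented orthonormal frame of the tangent planes of $\Sigma_{s,\tau}$. Consider the one-form on $[0,1]\times M$ given by
\[
\vartheta(v)=\sum_{i=1}^2\langle\nabla^N_ve_i,Je_i\rangle .
\]
It is the connection form of the line bundle $F^*\Lambda^2_{\mathbb C}TN$ with respect to the unit section $e_1\wedge e_2$. Therefore it is globally defined, and its differential is minus the Ricci form, namely $d\vartheta=-\kappa F^*\Omega$. On a Lagrangian surface the tensor $\langle B(\cdot,\cdot),J\cdot\rangle$ is totally symmetric, so the restriction of $\vartheta$ to $M$ is $\alpha$. Moreover, $\nabla^N_{\partial_s}e_i$ and $\nabla^N_{e_i}\partial_sF$ differ by a tangent vector, so that
\[
\vartheta(\partial_s)=\sum_i\langle\nabla^N_{e_i}(J\sigma^\sharp+\xi),Je_i\rangle=\diver\sigma+\alpha(\xi).
\]
Evaluating $d\vartheta=-\kappa F^*\Omega$ on $(\partial_s,e)$ and using \eqref{eq:omega}, we find
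\[
\partial_s\alpha=d\big(\diver\sigma+\alpha(\xi)\big)+\kappa\sigma.
\]
Together with \eqref{eq:closed}, this gives \eqref{eq:sigma}.
\end{proof}

\begin{prop}\label{prop:contr}
Assume that the path $(f_s)$ has Hamiltonian $K_s$. Then $\sigma=dk$, where
\begin{equation}\label{eq:heat}
\partial_\tau k=\Delta k+\kappa k,\qquad k|_{\tau=0}=K_s\circ f_s.
\end{equation}
The path $s\mapsto\Phi_\tau f_s$ is Hamiltonian, and its Hamiltonian $K_{s,\tau}=k\circ p^{-1}$ satisfies
\begin{equation}\label{eq:maxprinciple}
\osc K_{s,\tau}\le e^{\kappa\tau}\osc K_s,\qquad\|K_{s,\tau}\|_{L^\infty}\le e^{\kappa\tau}\|K_s\|_{L^\infty}.
\end{equation}
In particular, $\Phi_\tau$ preserves $\Ham$ and \eqref{eq:hofercontr} holds.
\end{prop}

\begin{proof}
Define $k$ by the ordinary differential equation $\partial_\tau k=\diver\sigma+\kappa k$, with the initial value in \eqref{eq:heat}. By \eqref{eq:sigma}, the form $\sigma-dk$ solves $\partial_\tau(\sigma-dk)=\kappa(\sigma-dk)$, and it vanishes at $\tau=0$. Hence $\sigma=dk$, which gives \eqref{eq:heat} and $\beta=dK_{s,\tau}$. The maximum principle for $e^{-\kappa\tau}k$ yields \eqref{eq:maxprinciple}. Since $\Phi_\tau\id=\id$, the group $\Ham$ is preserved. Integrating \eqref{eq:maxprinciple} in $s$ and taking the infimum over paths, we obtain \eqref{eq:hofercontr}.
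\end{proof}

\subsection{Comparison of the Gaussian densities}
The next lemma is the main step of the paper.

\begin{lemma}\label{lem:density}
There exists $\Lambda>0$, depending only on $N\subset\R^{2L}$, with the following property. Let $(f_s)$ be a Hamiltonian path, let $0<b<\ell$ and $\tau_*\ge2\ell$, and assume that the solution of \eqref{eq:heat} satisfies $|k|\le b$ for $s\in[0,1]$ and $\tau\in[0,\tau_*]$. Then
\begin{equation}\label{eq:density}
\Theta(\Sigma_{s,\tau_*-\nu};y,\nu)\le e^{2\Lambda\ell}\,\frac{\ell}{\ell-b}\;\Theta(\Sigma_{0,\tau_*-2\ell};y,2\ell)
\end{equation}
for all $s\in[0,1]$, $y\in\R^{2L}$ and $0<\nu\le\ell$.
\end{lemma}

\begin{proof}
\step{1}{Derivatives along the flow.}
For $\tau<\tau_*$ let
\[
G(z,\tau)=\frac1{4\pi(\tau_*-\tau)}\exp\Big(-\frac{|z-y|^2}{4(\tau_*-\tau)}\Big).
\]
All the integrals in this step and in the next one are over $\Sigma=\Sigma_{s,\tau}$. The mean curvature vector of $\Sigma$ in $\R^{2L}$ is $H+E$, where $E$ is orthogonal to $TN$ and $|E|\le C_0$, with $C_0$ depending only on the embedding of $N$. Let $Z$ be the component of $DG/G$ normal to $\Sigma$ in $\R^{2L}$. We split it as $Z=Z_1+Z_2$, with $Z_1$ tangent to $N$ and $Z_2$ orthogonal to $N$. As in \cite{huisken}, direct differentiation gives
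\[
\partial_\tau G+\diver_\Sigma DG=-|Z|^2G,\qquad\Delta G=\diver_\Sigma DG+\langle H+E,Z\rangle G,
\]
where $\partial_\tau G$ is taken at fixed $z$. The area element evolves at the rate $-|H|^2$. Thus, for a smooth function $w\ge0$ on the moving surface, an integration by parts yields
\begin{align*}
\partial_\tau\int wG&=\int(\partial_\tau w-\Delta w)G+\int\big(-|Z|^2+\langle2H+E,Z\rangle-|H|^2\big)wG\\
&=\int(\partial_\tau w-\Delta w)G-\int|H-Z_1|^2wG+\int\big(\langle E,Z_2\rangle-|Z_2|^2\big)wG\\
&\le\int(\partial_\tau w-\Delta w)G-\int|H-Z_1|^2wG+\frac{C_0^2}4\int wG.
\end{align*}
We set $\Lambda=2+C_0^2/4$ and
\[
R(s,\tau)=e^{-\Lambda\tau}\int G,\qquad Q(s,\tau)=e^{-\Lambda\tau}\int k^2G.
\]
By \eqref{eq:heat}, we have $(\partial_\tau-\Delta)k^2\le-2|\nabla k|^2+2k^2$. The choices $w=1$ and $w=k^2$ therefore give
\begin{equation}\label{eq:dissipation}
\partial_\tau R\le-e^{-\Lambda\tau}\int|H-Z_1|^2G,\qquad\partial_\tau Q\le-2e^{-\Lambda\tau}\int|\nabla k|^2G.
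\end{equation}

\step{2}{Derivative along the path.}
By \textsc{Lemma \ref{lem:variation}}, the normal velocity of $\Sigma_{s,\tau}$ with respect to $s$ is $J\nabla k$, which is tangent to $N$. The first variation formula and Young's inequality give
\[
\partial_s\int G=\int\langle Z_1-H,J\nabla k\rangle G\le\frac b2\int|H-Z_1|^2G+\frac1{2b}\int|\nabla k|^2G.
\]
Comparing with \eqref{eq:dissipation}, we arrive at
\begin{equation}\label{eq:conservation}
\partial_sR+\partial_\tau\Pi\le0,\qquad\text{where}\quad\Pi=\frac b2R+\frac1{4b}Q.
\end{equation}
The bound $|k|\le b$ implies $Q\le b^2R$, and hence $0\le\Pi\le bR$.

\step{3}{Integration over a trapezoid.}
Let $\tau_1=\tau_*-2\ell$, $\tau_2=\tau_*-\ell$ and
\[
I(s)=\int_{\tau_1+bs}^{\tau_2}R(s,\tau)\,d\tau.
\]
From \eqref{eq:conservation} we deduce
\[
I'(s)\le-bR(s,\tau_1+bs)+\Pi(s,\tau_1+bs)-\Pi(s,\tau_2)\le0.
\]
By \eqref{eq:dissipation}, the function $R$ is nonincreasing in $\tau$. Therefore, for $0<\nu\le\ell$,
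\[
(\ell-b)\,R(s,\tau_*-\nu)\le(\ell-b)\,R(s,\tau_2)\le I(s)\le I(0)\le\ell\,R(0,\tau_1).
\]
Since $R(s,\tau)=e^{-\Lambda\tau}\Theta(\Sigma_{s,\tau};y,\tau_*-\tau)$, this proves \eqref{eq:density}.
\end{proof}

\subsection{Delayed regularity}

\begin{prop}\label{prop:delayed}
Let $h\in\Ham$. There exist $\tau_0,c,C>0$ and constants $C_m$ such that, if $0<T\le\tau_0$ and $f\in\Ham$ satisfies $d_H(f,h)<cT$, then
\begin{equation}\label{eq:c1}
\|\Phi_Tf-\Phi_Th\|_{C^1}\le C\,\frac{d_H(f,h)}T,
\end{equation}
and $|\nabla^mB|\le C_mT^{-(m+1)/2}$ on the graph of $\Phi_Tf$ for every $m\ge0$. Moreover, for every $T>0$ the map $\Phi_T:(\Ham,d_H)\to(\Ham,C^\infty)$ is continuous.
\end{prop}

\begin{proof}
\step{1}{Curvature bounds.}
Fix $\varepsilon\in(0,1)$ with $(1+\varepsilon)^3\le1+\varepsilon_*$. By \eqref{eq:smalldensity}, we can choose $\tau_0\le\min\{1/2,\ell_*\}$ so that $e^{\Lambda\tau_0}\le1+\varepsilon$ and the graphs of $\Phi_\tau h$, $\tau\in[0,1]$, have density ratios at most $1+\varepsilon$ for all $y$ and all $\nu\le\tau_0$. We take $c\le\varepsilon/48$.

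Let $T\le\tau_0$ and $d_H(f,h)<\delta<cT$. After a reparametrization, there is a smooth Hamiltonian path with $f_0=h$, $f_1=f$ and $\osc K_s\le\delta$ for every $s$. We normalize $K_s$ to have zero mean, so that $|K_s|\le\delta$. By \eqref{eq:maxprinciple},
\[
|k|\le b:=3\delta\qquad\text{for}\quad\tau\in[0,1].
\]
Let $\ell=T/8$. Then $b\le\varepsilon\ell/2$, and thus $\ell/(\ell-b)\le1+\varepsilon$. \textsc{Lemma \ref{lem:density}} gives
\[
\Theta(\Sigma_{s,\tau_*-\nu};y,\nu)\le(1+\varepsilon)^3\le1+\varepsilon_*
\]
for all $s$, $y$, $\tau_*\in[2\ell,2T]$ and $\nu\le\ell$. We can then apply \textsc{Theorem \ref{thm:white}} at every time in $[T/2,T]$. Together with \eqref{eq:higher}, it yields
\begin{equation}\label{eq:curvature}
|\nabla^mB|\le C_mT^{-\frac{m+1}2}\qquad\text{on}\quad\Sigma_{s,\tau},\quad s\in[0,1],\quad\tau\in[3T/4,T].
\end{equation}

\step{2}{Derivatives of the Hamiltonian.}
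The induced metric evolves by $-2\langle H,B\rangle$. By \eqref{eq:curvature} and the Gauss equation, on $[3T/4,T]$ this tensor and the intrinsic curvature are bounded by $CT^{-1}$, and their gradients by $CT^{-3/2}$. Differentiating \eqref{eq:heat}, we therefore obtain
\begin{align*}
(\partial_\tau-\Delta)|\nabla k|^2&\le-2|\nabla^2k|^2+CT^{-1}|\nabla k|^2,\\
(\partial_\tau-\Delta)|\nabla^2k|^2&\le CT^{-1}|\nabla^2k|^2+CT^{-2}|\nabla k|^2.
\end{align*}
Let $\tau'=\tau-3T/4$ and $w=\tau'^2|\nabla^2k|^2+a_1\tau'|\nabla k|^2+a_2k^2$. If we choose first $a_1$ and then $a_2$ large enough, independently of $T$, we have $(\partial_\tau-\Delta)w\le2a_2k^2\le2a_2b^2$. The maximum principle gives $w\le Cb^2$. In particular,
\begin{equation}\label{eq:gradk}
|\nabla k|\le C\delta T^{-1/2},\qquad|\nabla^2k|\le C\delta T^{-1}\qquad\text{on}\quad\Sigma_{s,T}.
\end{equation}

\step{3}{The $C^1$ estimate.}
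As $s$ varies, the surfaces $\Sigma_{s,T}$ move with normal velocity $V=J\nabla k$. We regard $V$ as a function with values in $\R^{2L}$. Since $J$ is parallel in $N$, estimates \eqref{eq:curvature} and \eqref{eq:gradk} give
\[
|V|+|dV|\le C\big(|\nabla^2k|+(1+|B|)|\nabla k|\big)\le C\delta/T.
\]
Parametrize $\Sigma_{s,T}$ by maps $Y_s:M\to N$ with $\partial_sY_s=V\circ Y_s$ and $Y_0(x)=(x,\Phi_Th(x))$. Then $|\partial_s\,dY_s|\le C\delta T^{-1}|dY_s|$, and Gronwall's lemma implies
\[
\|Y_1-Y_0\|_{C^1}\le C\delta/T.
\]
Reducing $c$ if necessary, the inverse of $\pi_1\circ Y_1$ is also within $C\delta/T$ of the identity in $C^1$. Now $\Phi_Tf=(\pi_2\circ Y_1)\circ(\pi_1\circ Y_1)^{-1}$, and $\Phi_Th$ is bounded in $C^2$ for $T\le1$. Hence $\|\Phi_Tf-\Phi_Th\|_{C^1}\le C\delta/T$. Letting $\delta$ decrease to $d_H(f,h)$, we obtain \eqref{eq:c1}.

\step{4}{Continuity.}
Let $d_H(h_n,h)\to0$ and $T\le\tau_0$. By \eqref{eq:c1}, $\Phi_Th_n\to\Phi_Th$ in $C^1$. The second fundamental form of the graph of a map $\varphi$ is the normal part of $(0,\nabla d\varphi)$. By induction, bounds on $d\varphi$ and on $B,\dots,\nabla^mB$ thus give a bound on $\varphi$ in $C^{m+2}$. By \eqref{eq:curvature}, the sequence $\Phi_Th_n$ is bounded in every $C^m$, and so it converges in $C^\infty$. For $T>\tau_0$, it suffices to write $\Phi_T=\Phi_{T-\tau_0}\circ\Phi_{\tau_0}$.
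\end{proof}

\textsc{Theorem \ref{thm:flow}} follows from \textsc{Proposition \ref{prop:contr}} and \textsc{Proposition \ref{prop:delayed}}.

\subsection{Contractibility of the balls}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
\step{1}{The homotopy type.}
The map $(\tau,f)\mapsto\Phi_\tau f$ is continuous on $[0,\infty)\times\Ham$ for the $C^\infty$ topology. It is also continuous for the Hofer topology, because \eqref{eq:hofercontr} gives
\[
d_H(\Phi_\tau f,\Phi_{\tau'}h)\le e^{\kappa\tau}d_H(f,h)+d_H(\Phi_\tau h,\Phi_{\tau'}h),
\]
and the last term vanishes as $\tau\to\tau'$. The identity map $\iota:(\Ham,C^\infty)\to(\Ham,d_H)$ is continuous by \textsc{Lemma \ref{lem:chart}}, and $\Phi_1$ is continuous in the opposite direction by \textsc{Theorem \ref{thm:flow}}. The family $(\Phi_\tau)_{\tau\in[0,1]}$ is a homotopy from the identity to each of the compositions $\Phi_1\circ\iota$ and $\iota\circ\Phi_1$. This proves (iii).

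\step{2}{Positive genus.}
Let $\kappa\le0$. By \eqref{eq:hofercontr}, we have $\Phi_\tau(B_r)\subset B_r$. We claim that
\begin{equation}\label{eq:toid}
d_H(\Phi_\tau h,\id)\to0\quad\text{as}\quad\tau\to\infty,\qquad\forall h\in\Ham.
\end{equation}
For $\kappa=-1$, this follows from \eqref{eq:hofercontr}. For $\kappa=0$, the maps $\Phi_\tau h$ converge smoothly to a translation, by \textsc{Theorem \ref{thm:wang}}. A Hamiltonian diffeomorphism of a flat torus has zero mean displacement modulo the lattice, so this translation is the identity, and \eqref{eq:toid} follows.

We set $\Phi_\infty f=\id$ and check the continuity at $\tau=\infty$. If $\tau_n\to\infty$ and $d_H(h_n,h)\to0$, then
\[
d_H(\Phi_{\tau_n-1}h_n,\id)\le d_H(h_n,h)+d_H(\Phi_{\tau_n-1}h,\id)\to0.
\]
Applying $\Phi_1$, we deduce that $\Phi_{\tau_n}h_n\to\id$ in $C^\infty$. Hence $\Phi:[0,\infty]\times B_r\to B_r$ is a contraction to a point for both topologies. This proves (i).

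\step{3}{The sphere.}
Let $\kappa=1$, and let $\tau_0,c,C$ be the constants of \eqref{eq:delayed} for $h=\id$. Fix $C_1>1/c$ so large that every $\varphi\in\Ham$ with $\|\varphi-\id\|_{C^1}\le C/C_1$ belongs to the set $\mathcal U$ of \textsc{Lemma \ref{lem:chart}}. For $r\le r_0:=\tau_0/C_1$ and $T=C_1r$, estimate \eqref{eq:delayed} gives $\Phi_T(B_r)\subset\mathcal U$.

Let $f\in B_r$, and join $\id$ to $f$ by a Hamiltonian path $(f_s)$ of Hofer length less than $r$. The path lies in $B_r$, so that $(\Phi_Tf_s)$ lies in $\mathcal U$. By \eqref{eq:hj} and \eqref{eq:maxprinciple},
\begin{equation}\label{eq:oscS}
\osc S_{\Phi_Tf}\le\int_0^1\osc K_{s,T}\,ds<e^Tr.
\end{equation}
We first move $f$ along $\Phi_\tau f$, $\tau\in[0,T]$. We then move it along the maps with generating functions $\lambda S_{\Phi_Tf}$, as $\lambda$ decreases from $1$ to $0$. The first stage stays in $B_{e^Tr}$ by \eqref{eq:hofercontr}, and so does the second one by \eqref{eq:hj} and \eqref{eq:oscS}. Both stages are continuous for both topologies, by Step 1 and \textsc{Theorem \ref{thm:flow}}. Since $T\le1/2$, we have $e^Tr\le r+2C_1r^2$, which proves (ii).
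\end{proof}

\section{The flow and the hydrodynamic distance}\label{sec:l2}
In this section, derivatives, norms and integrals refer to the fixed metric $g$ on $M$, unless $\Sigma$ is indicated.

\subsection{Contraction and lower semicontinuity}
Let $f\in\SDiff$, and let $e_1,e_2$ be an orthonormal frame of its graph. We define a symmetric tensor on the second factor of $N$ by
\[
A_f=\sum_{i=1}^2d\pi_2(e_i)\otimes d\pi_2(e_i).
\]
If $\lambda$ and $\lambda^{-1}$ are the singular values of $df$, the eigenvalues of $A_f$ are $\lambda^2/(1+\lambda^2)$ and $1/(1+\lambda^2)$. Therefore
\begin{equation}\label{eq:trace}
A_f>0,\qquad\tr A_f=1.
\end{equation}
We have no control on the ellipticity or on the derivatives of $A_f$. The trace condition is nevertheless enough, by Bernstein's classical device for equations in nondivergence form in two variables.

\begin{prop}\label{prop:energy}
Let $(f_s)$ be a smooth path in $\SDiff$, and let $u=j\beta^\sharp$ be the velocity of the path $s\mapsto\Phi_\tau f_s$. Then, with $A=A_{\Phi_\tau f_s}$,
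\begin{equation}\label{eq:energy}
\frac12\,\partial_\tau\|u\|_{L^2}^2=-\int_M\tr\big(A(\nabla\beta)^2\big)+\frac\kappa2\|u\|_{L^2}^2.
\end{equation}
\end{prop}

\begin{proof}
We transfer \eqref{eq:sigma} to $M$ through the map $p=\pi_2\circ F$. Since $\beta$ is closed and $\partial_\tau p=d\pi_2H$, Cartan's formula gives
\[
\partial_\tau\sigma=p^*(\partial_\tau\beta)+d\big(\beta(d\pi_2H)\big).
\]
On the other hand, $\sigma$ is the restriction of $\pi_2^*\beta$ to $\Sigma$, so that
\[
\diver_\Sigma\sigma=\tr(A\nabla\beta)\circ p+\beta(d\pi_2H).
\]
The terms containing $H$ cancel in \eqref{eq:sigma}, and we obtain
\[
\partial_\tau\beta=d\big(\tr(A\nabla\beta)\big)+\kappa\beta.
\]
The tensor $\nabla\beta$ is symmetric, and $|u|=|\beta|$. Testing the equation with $\beta$, we find
\begin{equation}\label{eq:tested}
\frac12\,\partial_\tau\|u\|_{L^2}^2=-\int_M\tr(\nabla\beta)\,\tr(A\nabla\beta)+\kappa\|u\|_{L^2}^2.
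\end{equation}
The Cayley--Hamilton theorem and \eqref{eq:trace} give
\[
\tr(\nabla\beta)\,\tr(A\nabla\beta)=\tr\big(A(\nabla\beta)^2\big)+\det\nabla\beta,
\]
while Bochner's formula for closed one-forms reads
\[
2\int_M\det\nabla\beta=\int_M\big((\tr\nabla\beta)^2-|\nabla\beta|^2\big)=\kappa\|\beta\|_{L^2}^2.
\]
Substituting these two identities into \eqref{eq:tested}, we obtain \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arnold}]
By \eqref{eq:trace}, the integrand in \eqref{eq:energy} is nonnegative. Hence $e^{-\kappa\tau/2}\|u\|_{L^2}$ is nonincreasing in $\tau$. Integrating in $s$ and taking the infimum over paths, we obtain \eqref{eq:l2contr}.

Let now $d_H(h_n,h)\to0$ and fix $\tau>0$. By \textsc{Theorem \ref{thm:flow}}, $\Phi_\tau h_n\to\Phi_\tau h$ in $C^\infty$. Since $d_2$ is continuous for this topology, \eqref{eq:l2contr} gives
\[
d_2(\id,\Phi_\tau h)=\lim_{n\to\infty}d_2(\id,\Phi_\tau h_n)\le e^{\kappa\tau/2}\liminf_{n\to\infty}d_2(\id,h_n).
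\]
Letting $\tau\to0$, we obtain \eqref{eq:lsc}.
\end{proof}

\subsection{A Lyapunov function for the Euler equations}
Let $u$ be a solution of \eqref{eq:euler} and let $X_t$ be its flow, with $X_0=\id$. We pair the fluid velocity with the right-hand side of \eqref{eq:mcf}, and we define
\[
\mathcal L(t)=-\int_M\big\langle\partial_tX_t,\ \tr_{g+X_t^*g}\nabla dX_t\big\rangle .
\]

\begin{prop}\label{prop:lyapunov}
Let $q>2$ and let $u=j\beta^\sharp\in C([0,T];H^q)$ solve \eqref{eq:euler}. Then
\begin{equation}\label{eq:lyapunov}
\mathcal L(T)=\int_0^T\!\!\int_M\Big(\tr\big(A_{X_t}(\nabla\beta)^2\big)-\frac\kappa2|u|^2\Big)\,dt.
\end{equation}
\end{prop}

\begin{proof}
Assume first that $u$ is smooth, and consider the variation $X_{t,\tau}=\Phi_\tau X_t$. Since these maps preserve the area, $\partial_\tau X_{t,\tau}|_{\tau=0}=W_t\circ X_t$ with $\diver W_t=0$. The covariant acceleration of $X_t$ is $-\nabla P\circ X_t$, which is orthogonal to $W_t\circ X_t$ in $L^2$. The first variation of the action thus reduces to its boundary terms, namely
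\[
\partial_\tau\Big|_{\tau=0}\ \frac12\int_0^T\|\partial_tX_{t,\tau}\|_{L^2}^2\,dt=\mathcal L(0)-\mathcal L(T).
\]
We have $\mathcal L(0)=0$, and the left-hand side is computed by \eqref{eq:energy}. This proves \eqref{eq:lyapunov} for smooth solutions.

In general, we approximate $u(0)$ in $H^q$ by smooth divergence-free fields. By \cite{em}, the corresponding solutions are eventually defined and smooth on $[0,T]$, and their velocities and flows converge to $u$ and $X$ in $C([0,T];H^q)$. Since $H^q$ embeds in $C^1\cap H^2$, both sides of \eqref{eq:lyapunov} pass to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
If $X_T$ is an isometry, then $\nabla dX_T=0$ and $\mathcal L(T)=0$. For $\kappa\le0$, the two terms in \eqref{eq:lyapunov} are nonnegative, so both vanish. If $\kappa=-1$, this gives $u=0$. If $\kappa=0$, then $\nabla\beta=0$ by \eqref{eq:trace}. Thus $u$ is constant in space, and it is constant in time by the conservation of momentum. Finally, by right invariance, every closed geodesic can be translated to one with $X_0=X_T=\id$.
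\end{proof}

\end{document}
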